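\documentclass[11pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\spec}{sp}

\title[Idempotent multilinear multipliers]{Idempotent multilinear Schur and Fourier multipliers on non-commutative $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the $n$-linear Schur multiplier whose symbol is the indicator function of a domain in $\R^{n+1}$ with $C^1$ boundary, near a boundary point where no coordinate of the normal vanishes. For $n=2$ it is always bounded $S_{p_1}\times S_{p_2}\to S_p$ when $2<p_1,p_2,p'<\infty$. For $n\geq 3$ it is never bounded, whatever the exponents. By transference, the bilinear disc multiplier theorem holds for matrix valued functions with constants independent of the matrix size. The same is true for every bounded planar domain with real analytic boundary, whereas the trilinear Hilbert transform has no such extension. Our method also shows that triple correlations converge on average in every von Neumann dynamical system, which answers a question of Austin, Eisner and Tao.
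\end{abstract}

\maketitle

\section{Introduction}

The triangular truncation is bounded on the Schatten class $S_p$ for $1<p<\infty$ \cite{GK}. Under the transference between Fourier and Schur multipliers \cite{NR,CS} it corresponds to the Hilbert transform. Parcet, de la Salle and Tablate \cite{PST} showed that locally there is no other example of this kind. Near a transverse boundary point, the indicator function of a $C^1$ domain is an $S_p$-bounded symbol for $p\neq2$ precisely when it is a triangular truncation in suitable coordinates.

Caspers, Krishnaswamy-Usha and Vos \cite{CKV} extended transference to multilinear multipliers. They also showed that the bilinear Hilbert transform does not map $L_{p_1}(\R,S_{p_1})\times L_{p_2}(\R,S_{p_2})$ into $L_1(\R,S_1)$. The positive results of Amenta and Uraltsev \cite{AU} and of Di Plinio, Li, Martikainen and Vuorinen \cite{DLMV} require the three Schatten exponents to satisfy $\sum_j 1/\max(q_j,q_j')>1$, and no H\"older triple does so. These papers therefore leave open whether even a half-space gives a bounded bilinear Schur multiplier. Much more is known for scalar functions. The half-plane is a bilinear Fourier multiplier by Lacey and Thiele \cite{LT}, the disc is one by Grafakos and Li \cite{GL}, and an $L_3\times L_3\times L_3\to L_1$ bound for the trilinear Hilbert transform was recently obtained in \cite{OAI2}.

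\vspace{0.3cm}

In this paper we settle the local problem of \cite{PST} for multilinear symbols with real variables. Exponents always satisfy $1\leq p_1,\ldots,p_n\leq\infty$ and $p^{-1}=\sum_j p_j^{-1}$. For $n=2$ we say that they lie in the \emph{local $L_2$ range} if $2<p_1,p_2<\infty$ and $1<p<2$. Multiplicative boundedness means boundedness with matrix coefficients of arbitrary size, see Section \ref{Sect=Prelim}. The first main result (Theorems \ref{Thm=Lipschitz} and \ref{Thm=Lower}) is the following dichotomy.

\begin{theoremx}\label{ThmA}
Let $F$ be a real $C^1$ function near $y\in\R^{n+1}$ such that $F(y)=0$ and $\partial_jF(y)\neq0$ for $0\leq j\leq n$. For a small open box $V\ni y$ let $\phi_V$ be the indicator function of $\{x\in V: F(x)>0\}$.
\begin{enumerate}[(i)]
\item If $n=2$ and $V$ is small enough, then the Schur multiplier
\[
M_{\phi_V}:S_{p_1}(L_2(\R))\times S_{p_2}(L_2(\R))\to S_p(L_2(\R))
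\]
is multiplicatively bounded throughout the local $L_2$ range.
\item If $n\geq3$, then $M_{\phi_V}$ is not multiplicatively bounded for any $V$ and any exponents.
\end{enumerate}
\end{theoremx}

For $n=1$ the implicit function theorem turns $\phi_V$ into a triangular truncation. For $n=2$ the boundary cannot in general be flattened by changing the variables separately, so (i) does not reduce to the case of a half-space. In fact we only need $F$ to be bi-Lipschitz in each variable. We can also treat boundary points where a partial derivative vanishes, provided that the symbol is translation invariant and satisfies a doubling condition. This gives our second main result (Theorem \ref{Thm=Disc} and Corollary \ref{Cor=Trilinear}). Here $T_\Omega^{(N)}$ is the Fourier multiplier with symbol $1_\Omega$, acting on functions with values in the $N\times N$ matrices.

\begin{theoremx}\label{ThmB}
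\begin{enumerate}[(i)]
\item Let $\Omega\subseteq\R^2$ be a bounded domain with real analytic boundary, for instance a disc, or let $\Omega$ be a half-plane. In the local $L_2$ range,
\[
\sup_N\Vert T_\Omega^{(N)}:L_{p_1}(\R,S_{p_1}^N)\times L_{p_2}(\R,S_{p_2}^N)\to L_p(\R,S_p^N)\Vert<\infty .
\]
\item Let $n\geq3$. Let $\Omega\subseteq\R^n$ be a bounded domain with $C^1$ boundary, or the half-space $\{\xi_1+2\xi_2+\ldots+n\xi_n>0\}$. For all exponents there is $c>0$ such that for $N\geq16$,
\[
\Vert T_\Omega^{(N)}:L_{p_1}(\R,S_{p_1}^N)\times\ldots\times L_{p_n}(\R,S_{p_n}^N)\to L_p(\R,S_p^N)\Vert\geq c\log\log N .
\]
\end{enumerate}
\end{theoremx}

Thus the theorem of Grafakos and Li extends to the Schatten classes, and the theorem of \cite{OAI2} does not.

The same threshold appears in ergodic theory. Austin, Eisner and Tao \cite{AET} studied the averages of $\tau(a_0\alpha^n(a_1)\cdots\alpha^{(k-1)n}(a_{k-1}))$ in a finite von Neumann algebra. They showed that these may diverge for $k\geq4$, and that they converge for $k=3$ if $\alpha$ is ergodic. They left open the case $k=3$ without ergodicity. We settle it in Theorem \ref{Thm=AET}.

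\begin{theoremx}\label{ThmC}
Let $\cM$ be a von Neumann algebra with a faithful normal tracial state $\tau$, and let $\alpha$ be a $\tau$-preserving automorphism. For all $a_0,a_1,a_2\in\cM$ the averages
\[
\frac1N\sum_{n=1}^N\tau\big(a_0\,\alpha^n(a_1)\,\alpha^{2n}(a_2)\big)
\]
converge as $N\to\infty$.
\end{theoremx}

All positive results come from one estimate, Theorem \ref{Thm=Tree}. We cut the complement of the boundary into dyadic boxes. Each box contributes the trace of a product of three matrix blocks, and we bound this trace by the Gaussian mutual informations of adjacent blocks. Since $\log\det$ is submodular, these informations can be summed over the boxes. The only geometric input is a bound on how the boxes overlap in the three coordinate planes. No translation invariance is used, and this is why curved boundaries can be handled.

Several ideas are borrowed. Telescoping over a dyadic tree is the method of Kova\v{c} \cite{Kov}. To our knowledge, the idea of dominating the trace of a triple product by increments of a spectral energy originates in the recent work on the triangular Hilbert transform \cite{OAI1}, although we use no result from there. The exponents are moved with Cuculescu's projections \cite{Cuc}. The lower bound is a finite dimensional form of the observation in \cite{AET} that non-commutative correlations of four operators can be prescribed at will.

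\vspace{0.3cm}

Section \ref{Sect=Prelim} fixes the definitions and reduces everything to matrices. Section \ref{Sect=Tree} contains the main estimate, and Section \ref{Sect=Bilinear} applies it to bilinear multipliers. The lower bounds are proved in Section \ref{Sect=Lower}, which can be read directly after Section \ref{Sect=Prelim}. Theorem \ref{ThmC} is proved in Section \ref{Sect=Ergodic}.

\section{Preliminaries}\label{Sect=Prelim}

\subsection{Notational conventions}
$M_N$ denotes the complex $N\times N$ matrices, and $S_p^N$ is $M_N$ with the Schatten (quasi-)norm $\mathrm{Tr}(|A|^p)^{1/p}$. A box is a product of intervals. A dyadic interval has the form $[m2^k,(m+1)2^k)$ with $m,k\in\Z$, and dyadic rectangles and boxes are products of dyadic intervals of possibly different lengths. We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$. For $n=2$ we set $p_0=p'$, so that the local $L_2$ range is
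\begin{equation}\label{Eqn=Range}
2<p_0,p_1,p_2<\infty,\qquad \frac1{p_0}+\frac1{p_1}+\frac1{p_2}=1 .
\end{equation}

\subsection{Multilinear Schur and Fourier multipliers}
We identify Hilbert--Schmidt operators on $L_2(\R)\otimes\C^N$ with their $M_N$-valued kernels. For a bounded Borel function $\phi$ on $\R^{n+1}$ put
\[
M_\phi^{(N)}(A_1,\ldots,A_n)(x_0,x_n)=\int\phi(x_0,\ldots,x_n)A_1(x_0,x_1)\cdots A_n(x_{n-1},x_n)\,dx_1\cdots dx_{n-1}.
\]
For a bounded Borel function $\phi$ on $\R^n$ and $M_N$-valued Schwartz functions $f_j$ put
\[
T_\phi^{(N)}(f_1,\ldots,f_n)(t)=\int\phi(\xi)\widehat{f_1}(\xi_1)\cdots\widehat{f_n}(\xi_n)e^{2\pi it(\xi_1+\ldots+\xi_n)}\,d\xi .
\]
The first map is considered on $S_{p_1}\times\ldots\times S_{p_n}\to S_p$, and the second on the spaces in Theorem \ref{ThmB}. As in \cite{CKV}, the multiplicatively bounded norms $\Vert M_\phi\Vert_{mb}$ and $\Vert T_\phi\Vert_{mb}$ are the suprema of their norms over $N$. A symbol $\phi$ on $\R^n$ gives the symbol
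\[
\widetilde\phi(x_0,\ldots,x_n)=\phi(x_0-x_1,\ldots,x_{n-1}-x_n).
\]
We use the following case of \cite[Corollary 4.2]{CKV}. If $1<p,p_1,\ldots,p_n<\infty$ and $\phi\in C_b(\R^n)$, then
\begin{equation}\label{Eqn=Transference}
\Vert T_\phi\Vert_{mb}\leq\Vert M_{\widetilde\phi}\Vert_{mb}.
\end{equation}

\subsection{Reduction to matrices}
Let $X=(X_0,\ldots,X_n)$ be self-adjoint matrices in $M_N$, with spectral projections $E^j_x$. For $\phi:\R^{n+1}\to\C$ set
\[
M_\phi^X(A_1,\ldots,A_n)=\sum_{x}\phi(x)\,E^0_{x_0}A_1E^1_{x_1}\cdots A_nE^n_{x_n}.
\]
Let $[\phi]$ be the supremum, over $N$ and $X$, of the norm of $M_\phi^X:S^N_{p_1}\times\ldots\times S^N_{p_n}\to S^N_p$. It does not change if the variables are translated or dilated separately.

\begin{lemma}\label{Lem=Matrices}
Let $\phi$ on $\R^{n+1}$ and $\psi$ on $\R^n$ be bounded Borel functions. In (i) and (ii) assume $1<p,p_1,\ldots,p_n<\infty$.
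\begin{enumerate}[(i)]
\item If $\phi$ is continuous at almost every point, then $\Vert M_\phi\Vert_{mb}\leq[\phi]$.
\item $\Vert T_\psi\Vert_{mb}\leq[\widetilde\psi]$.
\item If $\phi$ is constant near each point of $\prod_j\spec(X_j)$, then $\Vert M^X_\phi\Vert\leq\Vert M_\phi^{(N)}\Vert$. If $\widetilde\psi$ is constant near each such point, then $\Vert M^X_{\widetilde\psi}\Vert\leq C\Vert T_\psi^{(N)}\Vert$, where $C$ depends only on the exponents.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By density we may take kernels $A_j$ that are compactly supported dyadic step functions. Let $\phi_k(x)=\phi(2^{-k}\lfloor2^kx\rfloor)$, with coordinatewise rounding. For large $k$ the operator $M^{(N)}_{\phi_k}(A_1,\ldots,A_n)$ has the form $M_\phi^X(A_1,\ldots,A_n)$ on a finite dimensional space of step functions. It converges in $S_2$ to $M_\phi^{(N)}(A_1,\ldots,A_n)$, and the $S_p$-norm is lower semicontinuous.

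(ii) Translating $\psi$ translates the variables of $\widetilde\psi$. Hence a mollification $\psi_\epsilon$ of $\psi$ satisfies $[\widetilde{\psi_\epsilon}]\leq[\widetilde\psi]$. Apply (i) and \eqref{Eqn=Transference} to $\psi_\epsilon$, let $\epsilon\to0$ and use Fatou's lemma.

(iii) Let $\chi_x\in L_2(\R)$ be the normalized indicator function of a very short interval around $x$, and consider the isometries $V_j=\sum_x\chi_x\otimes E^j_x$. Then $M_\phi^{(N)}$ sends $(V_{j-1}A_jV_j^*)_j$ to $V_0M_\phi^X(A_1,\ldots,A_n)V_n^*$. For the second claim let $g\neq0$ be a Schwartz function with $\widehat g$ supported very close to $0$, and let $f_j(t)=g(t)e^{2\pi itX_{j-1}}A_je^{-2\pi itX_j}$. Then
\[
T^{(N)}_\psi(f_1,\ldots,f_n)(t)=g(t)^ne^{2\pi itX_0}M^X_{\widetilde\psi}(A_1,\ldots,A_n)e^{-2\pi itX_n}.
\]
The claim follows with $C=\prod_j\Vert g\Vert_{p_j}/\Vert g^n\Vert_p$, which is invariant under dilations of $g$.
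\end{proof}

\section{A trilinear estimate on trees of boxes}\label{Sect=Tree}

In this section $\cN$ is a von Neumann algebra with a faithful normal finite trace $\tau$, not necessarily normalized, and $\Vert A\Vert_r=\tau(|A|^r)^{1/r}$. The index $j$ runs through $\Z/3\Z$. We fix three projection valued measures $P^j$ on $\R$ with values in $\cN$. For a box $Q=I_0\times I_1\times I_2$ set
\[
\Lambda_Q(A_1,A_2,A_0)=\tau(P^0_{I_0}A_1P^1_{I_1}A_2P^2_{I_2}A_0).
\]

\subsection{Trees}
A \emph{tree} is obtained from a dyadic box in $\R^3$, its root, by finitely many steps. In each step a box is bisected in one coordinate. The boxes that get bisected are called internal and the remaining ones are the leaves. The leaves partition the root.

The \emph{$j$-th plane} is the plane of the coordinates $j-1$ and $j$. If an internal box is bisected in one of these two coordinates, it defines a \emph{cut} in the $j$-th plane: the rectangle $I_{j-1}\times I_j$ together with its two halves. Cuts coming from different boxes are counted as different. Two cuts are \emph{compatible} if their rectangles are disjoint, or if one of the rectangles lies in a half of the other. The tree has \emph{multiplicity at most $D$} if every cut is incompatible with fewer than $D$ other cuts in its plane.

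\begin{theorem}\label{Thm=Tree}
Assume \eqref{Eqn=Range}. For every tree of multiplicity at most $D$ and all $A_j\in\cN$,
\[
\sum_{Q\text{ leaf}}|\Lambda_Q(A_1,A_2,A_0)|\leq C D\,\Vert A_0\Vert_{p_0}\Vert A_1\Vert_{p_1}\Vert A_2\Vert_{p_2},
\]
where $C$ depends only on the exponents.
\end{theorem}

The multiplicity enters through the following lemma.

\begin{lemma}\label{Lem=Packing}
Let $\Delta\geq0$ be a function on the dyadic subrectangles of a dyadic rectangle $R_0$. Assume that $\Delta(R)\geq\Delta(R')+\Delta(R'')$ whenever $R',R''$ are the halves of a bisection of $R$. Then every finite family of pairwise compatible cuts in $R_0$ satisfies
\[
\sum\big(\Delta(R)-\Delta(R')-\Delta(R'')\big)\leq\Delta(R_0).
\]
\end{lemma}

\begin{proof}
We use induction on the ratio between the area of $R_0$ and the least area in the family. The empty family is trivial. If $R_0$ is the rectangle of a cut, then each of the other cuts lies in one of its halves, and we apply the induction hypothesis to these halves. Suppose that it is not. The family cannot contain both a rectangle of full width and one of full height, since these would intersect, and by compatibility one of them would be $R_0$. So there is a bisection of $R_0$ that divides no rectangle of the family, and we again apply the induction hypothesis to the halves.
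\end{proof}

\subsection{Logarithmic determinants}
For $a\in\cN_+$ let $\ell(a)=\tau(\log(1+a))$. The function $\ell$ is increasing, $0\leq\ell(a)\leq\tau(a)$, and $\ell(b^*b)=\ell(bb^*)$. The Fuglede--Kadison determinant \cite{FK} is multiplicative, so that
\begin{equation}\label{Eqn=Chain}
\ell(bb^*+c)-\ell(c)=\ell\big(b^*(1+c)^{-1}b\big),\qquad b\in\cN,\ c\in\cN_+ .
\end{equation}
The right side decreases in $c$. Consequently, for positive $a,a',a'',c$ with $a\leq a'+a''$,
\begin{equation}\label{Eqn=Submodular}
\ell(a+c)+\ell(c)\leq\ell(a'+c)+\ell(a''+c).
\end{equation}
Taking $c=0$ and using $\ell(qaq)=\ell(a^{1/2}qa^{1/2})$, we get for projections $q\leq q'+q''$ that
\begin{equation}\label{Eqn=Fischer}
\ell(qaq)\leq\ell(q'aq')+\ell(q''aq'').
\end{equation}
For $b,c\in\cN$ we define
\[
\delta(b,c)=\ell(b^*b)+\ell(cc^*)-\ell(b^*b+cc^*).
\]
For matrices this is the mutual information between noisy observations of $bg$ and $c^*g$, where $g$ is a standard Gaussian vector. Clearly $0\leq\delta(b,c)\leq\Vert b\Vert_2^2$.

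\begin{lemma}\label{Lem=Trace}
For contractions $b_0,b_1,b_2\in\cN$,
\[
|\tau(b_0b_1b_2)|\leq13\int_0^1t^2\sum_j\delta(b_j/t,b_{j+1}/t)\,dt .
\]
\end{lemma}

\begin{proof}
Let $\kappa(b)=b(1+b^*b)^{-1/2}=(1+bb^*)^{-1/2}b$, which is a contraction. For $b,c\in\cN$ put $k=\kappa(b)\kappa(c)$. Since $(1+b^*b)^{-1}=1-b^*(1+bb^*)^{-1}b$, we have
\[
1+c^*(1+b^*b)^{-1}c=(1+c^*c)^{1/2}(1-k^*k)(1+c^*c)^{1/2}.
\]
By \eqref{Eqn=Chain} this gives
\begin{equation}\label{Eqn=Corner}
\delta(b,c)=-\tau(\log(1-k^*k))\geq\Vert\kappa(b)\kappa(c)\Vert_2^2 .
\end{equation}

Write $\kappa_j=\kappa(b_j/t)$ and $k_j(t)=\kappa_j\kappa_{j+1}$. The operator $t\kappa_j$ tends to $0$ as $t\to0$ and to $b_j$ as $t\to\infty$. Its derivative is $\kappa_j\kappa_j^*\kappa_j$, because the derivative of $ts(t^2+s^2)^{-1/2}$ in $t$ is $s^3(t^2+s^2)^{-3/2}$. Hence
\[
\tau(b_0b_1b_2)=\int_0^\infty t^2\sum_j\tau\big(k_{j-1}(t)\,\kappa_j^*\,k_j(t)\big)\,dt,
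\]
and so $|\tau(b_0b_1b_2)|\leq\int_0^\infty t^2\sum_j\Vert k_j(t)\Vert_2^2\,dt$. Now
\[
k_j(t)=(t^2+b_jb_j^*)^{-1/2}\,b_jb_{j+1}\,(t^2+b_{j+1}^*b_{j+1})^{-1/2}.
\]
Thus $\Vert k_j(t)\Vert_2\leq t^{-2}\Vert b_jb_{j+1}\Vert_2$ for all $t$, and $\Vert b_jb_{j+1}\Vert_2\leq2\Vert k_j(t)\Vert_2$ for $t\leq1$. It follows that
\[
\int_1^\infty t^2\Vert k_j(t)\Vert_2^2\,dt\leq\Vert b_jb_{j+1}\Vert_2^2\leq12\int_0^1t^2\Vert k_j(t)\Vert_2^2\,dt .
\]
Together with \eqref{Eqn=Corner} this proves the lemma.
\end{proof}

\subsection{Summation over the leaves}
Fix a tree. For each $j$ and each dyadic subinterval $I$ of the $j$-th side of the root, let $q^j_I\leq P^j_I$ be a projection. We call these projections \emph{admissible} if $q^j_I\leq q^j_{I'}+q^j_{I''}$ for the halves $I',I''$ of $I$. The basic example is $q^j_I=P^j_I$. We set
\[
B_j^Q=q^{j-1}_{I_{j-1}}A_jq^j_{I_j},\qquad \delta_j(Q)=\delta(B_j^Q,B_{j+1}^Q).
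\]
For a rectangle $R=I\times J$ in the $j$-th plane set
\[
h_j(R)=\ell\big(|q^{j-1}_IA_jq^j_J|^2\big),\qquad \Delta_j(R)=\Vert P^{j-1}_IA_jP^j_J\Vert_2^2-h_j(R)\geq0 .
\]
If an internal box $Q$ defines a cut $(R,R',R'')$ in the $j$-th plane, let
\[
\iota_j(Q)=h_j(R')+h_j(R'')-h_j(R)=\Delta_j(R)-\Delta_j(R')-\Delta_j(R'').
\]
Otherwise let $\iota_j(Q)=0$. By \eqref{Eqn=Fischer}, the function $\Delta_j$ satisfies the hypothesis of Lemma \ref{Lem=Packing}.

\begin{lemma}\label{Lem=Step}
If $Q$ is bisected into $Q'$ and $Q''$, then
\[
\delta_j(Q')+\delta_j(Q'')\leq\delta_j(Q)+\iota_j(Q)+\iota_{j+1}(Q).
\]
\end{lemma}

\begin{proof}
Suppose that coordinate $j-1$ is bisected. Let $a,a',a''$ be the values of $B_j^*B_j$ at $Q,Q',Q''$, so that $a\leq a'+a''$. The operator $c=B_{j+1}B_{j+1}^*$ is the same for the three boxes. Then
\[
\delta_j(Q')+\delta_j(Q'')-\delta_j(Q)=\iota_j(Q)+\ell(c)+\ell(a+c)-\ell(a'+c)-\ell(a''+c),
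\]
which is at most $\iota_j(Q)$ by \eqref{Eqn=Submodular}. The case of coordinate $j+1$ is symmetric. If coordinate $j$ is bisected, put $a=A_j^*q^{j-1}_{I_{j-1}}A_j+A_{j+1}q^{j+1}_{I_{j+1}}A_{j+1}^*$, and let $q,q',q''$ be the projections $q^j$ of $I_j$ and its halves. The same difference now equals
\[
\iota_j(Q)+\iota_{j+1}(Q)+\ell(qaq)-\ell(q'aq')-\ell(q''aq''),
\]
and we conclude by \eqref{Eqn=Fischer}.
\end{proof}

\begin{proposition}\label{Prop=Balanced}
Let the tree have multiplicity at most $D$ and let the $q^j_I$ be admissible. Suppose that $\Vert B_j^Q\Vert\leq\epsilon_j$ for all $j$ and all leaves $Q$, where $\epsilon_j>0$. Then
\[
\sum_{Q\text{ leaf}}|\tau(B_1^QB_2^QB_0^Q)|\leq39D\,\epsilon_0\epsilon_1\epsilon_2\sum_j\epsilon_j^{-2}\Vert A_j\Vert_2^2 .
\]
\end{proposition}

\begin{proof}
By homogeneity we may take $\epsilon_j=1$. A greedy colouring divides the cuts in the $j$-th plane into $D$ families of pairwise compatible cuts. So Lemma \ref{Lem=Packing} gives $\sum_Q\iota_j(Q)\leq D\Vert A_j\Vert_2^2$. Summing Lemma \ref{Lem=Step} over the internal boxes, we get
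\[
\sum_{Q\text{ leaf}}\sum_j\delta_j(Q)\leq\sum_j\delta_j(\text{root})+2D\sum_j\Vert A_j\Vert_2^2\leq3D\sum_j\Vert A_j\Vert_2^2 .
\]
Apply this to the operators $A_j/t$, multiply by $t^2$, integrate over $0<t<1$ and use Lemma \ref{Lem=Trace}.
\end{proof}

\subsection{General exponents}

\begin{proposition}\label{Prop=Restricted}
Let $A_j$ be contractions with $\Vert A_j\Vert_2^2\leq m_j$. Let $0<m\leq m'\leq m''$ be the numbers $m_j$ in increasing order. For a tree of multiplicity at most $D$,
\[
\sum_{Q\text{ leaf}}|\Lambda_Q(A_1,A_2,A_0)|\lesssim D\sqrt{mm'}\,\big(1+\log(m''/m)\big).
\]
\end{proposition}

\begin{proof}
After a cyclic relabelling we have $m''=m_0$. We first recall Cuculescu's construction. Fix $j$, $w\in\cN_+$ and $\lambda>0$. For intervals $I$ shorter than all sides occurring in the tree put $q_I=P^j_I$. For longer intervals put recursively
\[
\overline q_I=q_{I'}+q_{I''},\qquad q_I=\overline q_I\,1_{[0,\lambda]}(\overline q_Iw\overline q_I).
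\]
These projections are admissible, and $\Vert q_Iwq_I\Vert\leq\lambda$ for all sides $I$ occurring in the tree. The differences $\overline q_I-q_I$ are pairwise orthogonal, and $\lambda\tau(\overline q_I-q_I)\leq\tau((\overline q_I-q_I)w)$. Let $q$ be the complement of their sum. Then
\begin{equation}\label{Eqn=Cuculescu}
\tau(1-q)\leq\tau(w)/\lambda,\qquad P^j_Iq=q_Iq\quad\text{for all }I .
\end{equation}

Let $\mu_k=4^km$, and let $K\geq0$ be least with $\mu_K\geq m_0$. For $0\leq k\leq K$ we perform the construction twice:
\[
\text{for }j=0\text{ with }w=A_1A_1^*,\ \lambda=m_1/\mu_k;\qquad
\text{for }j=2\text{ with }w=A_2^*A_2,\ \lambda=m_2/\mu_k .
\]
Let $e_k$ (for $j=0$) and $f_k$ (for $j=2$) be the infimum of the projections $q$ obtained at the levels $0,\ldots,k$. Put $e_{-1}=f_{-1}=1$ and $e_{K+1}=f_{K+1}=0$. For $k\leq K$ both $\tau(1-e_k)$ and $\tau(1-f_k)$ are at most $\frac43\mu_k$. Write $A_0=\sum_{k=0}^{K+1}C_k$, where
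\[
C_k=f_{k-1}A_0e_{k-1}-f_kA_0e_k=(f_{k-1}-f_k)A_0e_{k-1}+f_kA_0(e_{k-1}-e_k).
\]
Then $\Vert C_k\Vert\leq2$ and $\Vert C_k\Vert_2^2\leq3\mu_k$. For $k=K+1$ the latter bound holds because $m_0\leq\mu_K$.

Fix $k$. Let $q^0_I$ and $q^2_I$ be the projections of level $k-1$, with $q^j_I=P^j_I$ if $k=0$, and let $q^1_I=P^1_I$. Since $C_k=f_{k-1}C_ke_{k-1}$, it follows from \eqref{Eqn=Cuculescu} that
\[
\Lambda_Q(A_1,A_2,C_k)=\tau(q^0_{I_0}A_1q^1_{I_1}A_2q^2_{I_2}C_k).
\]
Moreover $\Vert q^0_{I_0}A_1\Vert^2\leq4m_1/\mu_k$ and $\Vert A_2q^2_{I_2}\Vert^2\leq4m_2/\mu_k$. For $k=0$ this holds because the right sides exceed $1$. Proposition \ref{Prop=Balanced} now gives
\[
\sum_{Q\text{ leaf}}|\Lambda_Q(A_1,A_2,C_k)|\lesssim D\,\frac{\sqrt{m_1m_2}}{\mu_k}\,\mu_k=D\sqrt{mm'} .
\]
Summing over the $K+2$ values of $k$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm=Tree}]
Let $\Vert A\Vert_r=1$ and $e_l=1_{(2^{l-1},2^l]}(|A|)$. For $i\in\Z$ let $Z_i$ be the set of $l$ with $2^{i-1}<\tau(e_l)\leq2^i$. If $Z_i$ is not empty, put $s_i=2^{\max Z_i}$ and $A^{(i)}=s_i^{-1}A\sum_{l\in Z_i}e_l$. Otherwise put $s_i=0$ and $A^{(i)}=0$. Then $A=\sum_is_iA^{(i)}$ in $L_r$, each $A^{(i)}$ is a contraction with $\Vert A^{(i)}\Vert_2^2\leq2^{i+1}$, and $\sum_i2^is_i^r\leq2^{r+1}$.

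Normalize $\Vert A_j\Vert_{p_j}=1$ and decompose each $A_j$ in this way. The sequences $c_j(i)=2^{i/p_j}s_{j,i}$ are bounded in $\ell_{p_j}(\Z)$. Given $(i_0,i_1,i_2)$, write its entries in increasing order as $i,\ i+u,\ i+u+v$, and let $p_a$ and $p_b$ be the exponents attached to the first and the last of them. Then
\[
\sum_j\frac{i_j}{p_j}-\frac{i+(i+u)}2=u\Big(\frac12-\frac1{p_a}\Big)+\frac v{p_b}\geq\eta\,(u+v),
\]
where $\eta>0$ by \eqref{Eqn=Range}. By Proposition \ref{Prop=Restricted} the sum over the leaves is
\[
\lesssim D\sum_{i_0,i_1,i_2}c_0(i_0)c_1(i_1)c_2(i_2)\,(1+u+v)\,2^{-\eta(u+v)} .
\]
Fix the differences $i_1-i_0$ and $i_2-i_0$, apply H\"older's inequality in $i_0$, and then sum over the differences.
\end{proof}

\section{Upper bounds for bilinear multipliers}\label{Sect=Bilinear}

In this section $n=2$ and the exponents satisfy \eqref{Eqn=Range}. We apply Theorem \ref{Thm=Tree} with $\cN=M_N$ and with $P^j$ the spectral measure of $X_j$. Suppose that the root of a tree contains $\prod_j\spec(X_j)$, and that on each leaf an indicator function $\phi$ takes at most one value at the points of this finite set. Then $\mathrm{Tr}(M_\phi^X(A_1,A_2)A_0)$ is a sum of terms $\Lambda_Q$ over some of the leaves. By duality,
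\begin{equation}\label{Eqn=Apply}
\Vert M_\phi^X\Vert\lesssim D .
\end{equation}
It remains to construct trees of bounded multiplicity.

\subsection{Lipschitz boundaries}

\begin{theorem}\label{Thm=Lipschitz}
Let $V\subseteq\R^3$ be an open box, possibly unbounded. Let $F:V\to\R$ satisfy
\[
K^{-1}|x-x'|\leq|F(x)-F(x')|\leq K|x-x'|
\]
whenever $x,x'\in V$ differ in only one coordinate. Let $\phi$ be the indicator function of $\{x\in V:F(x)>0\}$. Then $\Vert M_\phi\Vert_{mb}\leq[\phi]\leq CK^2$, where $C$ depends only on the exponents.
\end{theorem}

\begin{proof}
The zero set of $F$ is a null set, so the first inequality is Lemma \ref{Lem=Matrices}. For the second we may compress the $A_j$ and assume that $\prod_j\spec(X_j)\subseteq V$. After a translation this finite set lies in a dyadic cube, which we take as the root. Fix $r_0>0$ so small that a cube of side $r_0$ contains at most one of its points. If a cube has side greater than $r_0$ and contains a zero of $F$, we divide it into eight cubes by bisecting the coordinates $0,1,2$ in turn. This creates seven internal boxes. On the part in $V$ of any other cube of side greater than $r_0$, the function $F$ has constant sign. Hence \eqref{Eqn=Apply} applies.

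Cuts arising from cubes of different sizes are compatible. So are cuts arising from cubes of the same side $r$ that lie over different squares of the plane in question. Suppose that two cubes of side $r$ lie over the same square and contain zeros $x$ and $x'$. Let $x''$ agree with $x$ in the two coordinates of the plane and with $x'$ in the remaining one. Then $|F(x'')|\leq2Kr$, whence $|x''-x|\leq2K^2r$. So at most $2K^2+2$ such cubes lie over one square, and the multiplicity is at most $7(2K^2+2)$.
\end{proof}

This proves Theorem \ref{ThmA}(i).

\subsection{Degenerate directions}
The next result allows the derivative in $x_0$ to vanish. The boxes then have to be long in that direction.

\begin{proposition}\label{Prop=Doubling}
Let $\gamma:\R\to\R$ be strictly monotone and $\frac12$-Lipschitz. For a bounded interval $U$ let $\nu(U)$ be the length of $\gamma(U)$, and assume that $\nu(2U)\leq K\nu(U)$, where $2U$ is the concentric interval of twice the length. Let $\phi$ be the indicator function of $\{x:x_1-x_2>\gamma(x_0-x_1)\}$. Then $[\phi]$ is bounded in terms of $K$ and the exponents.
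\end{proposition}

\begin{proof}
Implicit constants in this proof may depend on $K$. As for every doubling measure on the line, there is $\beta>0$ such that for intervals $U'\subseteq U$,
\begin{equation}\label{Eqn=Doubling}
(|U'|/|U|)^{1/\beta}\lesssim\nu(U')/\nu(U)\lesssim(|U'|/|U|)^{\beta}.
\end{equation}

Let $s\in\Z$ and $r=2^{-s}$. Call a dyadic box $I_0\times I_1\times I_2$ an \emph{$s$-box} if $|I_1|=|I_2|=r$ and $I_0$ is a maximal dyadic interval with $\nu(I_0-I_1)\leq r$. Intervals of length $r$ satisfy this inequality, so $|I_0|\geq r$, and the $s$-boxes partition $\R^3$. By maximality and \eqref{Eqn=Doubling}, the interval $U=I_0-I_1$ satisfies
\[
|U|\asymp|I_0|,\qquad\nu(U)\asymp r .
\]
If $I_1'$ is a half of $I_1$ and $\nu(I_0'-I_1')\leq r/2$, then $\nu(I_0'-I_1)\leq r/2+r/4$. So the $(s+1)$-boxes refine the $s$-boxes. By \eqref{Eqn=Doubling}, an $(s+1)$-box inside an $s$-box has $|I_0'|\gtrsim|I_0|$. Hence an $s$-box is divided into $(s+1)$-boxes by a bounded number of bisections, first in the coordinates $1,2$ and then in the coordinate $0$.

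Translate all variables by the same amount, so that $\prod_j\spec(X_j)$ lies in a single $s$-box for some very negative $s$. Take this box as the root. Divide an $s$-box as above whenever it meets the surface $S=\{x_1-x_2=\gamma(x_0-x_1)\}$, and stop once the boxes separate the spectral points. Then \eqref{Eqn=Apply} applies, and we must bound the multiplicity.

Let $Q$ be an $s$-box and $Q'$ an $s'$-box, with $s'\geq s$, containing points $x,x'\in S$. Put $u=x_0-x_1\in U$ and $u'=x_0'-x_1'\in U'$, and let $U^*$ be the convex hull of $U\cup U'$. Assume that the projections of $Q$ and $Q'$ to one of the three planes intersect, as otherwise their cuts in that plane are compatible. The cuts are also compatible if both sides of $Q'$ in that plane are at most as long as the corresponding sides of all $(s+1)$-boxes in $Q$. In that case we say that $Q'$ is small.

Consider the plane of the coordinates $1,2$. If $s'>s$, then $Q'$ is small. If $s'=s$, then $|\gamma(u)-\gamma(u')|\leq2r$ and so $\nu(U^*)\leq4r$. By \eqref{Eqn=Doubling} we get $|U^*|\asymp|I_0|\asymp|I_0'|$. This leaves a bounded number of choices for either box when the other is given.

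Consider one of the two planes containing the coordinate $0$. On $S$ we have $x_0-x_1=u$ and $x_0-x_2=u+\gamma(u)$, and the latter is a bi-Lipschitz function of $u$. In both cases it follows that $|U^*|\lesssim\max(|I_0|,|I_0'|)$. If $Q'$ is not small, then $s'=s$ or $|I_0'|\gtrsim|I_0|$. In the second case $r\lesssim\nu(U^*)\lesssim\nu(U')\leq2^{-s'}$. So $s'-s$ is bounded, and \eqref{Eqn=Doubling} yields $|I_0|\asymp|I_0'|$ and $|\gamma(u)-\gamma(u')|\lesssim r$. Thus $x_1-x_2$ and $x_1'-x_2'$ differ by $O(r)$. Therefore corresponding sides of $Q$ and $Q'$ have comparable lengths, and their distance is bounded by a multiple of this length. Again only a bounded number of choices remains.
\end{proof}

\subsection{Fourier multipliers}

\begin{theorem}\label{Thm=Disc}
Let $\Omega\subseteq\R^2$ be a half-plane or a bounded domain with real analytic boundary. Then $\Vert T_{1_\Omega}\Vert_{mb}<\infty$ in the local $L_2$ range. For half-planes the bound does not depend on $\Omega$.
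\end{theorem}

\begin{proof}
By Lemma \ref{Lem=Matrices} it suffices to show that $[\widetilde\psi]<\infty$ for some $\psi$ equal to $1_\Omega$ almost everywhere. For a half-plane, $\widetilde{1_\Omega}$ is the indicator function of a half-space. If all three variables occur in it, we dilate them separately and apply Theorem \ref{Thm=Lipschitz} with $K=1$. Otherwise we have a triangular truncation of one of the $A_j$, which is bounded on $S_{p_j}$ \cite{GK}.

Now let $\Omega$ be bounded. For $\chi\in C_c^\infty(\R^2)$ the symbol $\widetilde\chi$ is an absolutely convergent integral of products of unimodular functions of one variable. Hence $[\widetilde\chi\phi]\leq\Vert\widehat\chi\Vert_1[\phi]$ for every $\phi$. By a partition of unity it is enough to find, for each $\xi\in\partial\Omega$, a symbol $\psi$ with $[\widetilde\psi]<\infty$ that equals $1_\Omega$ almost everywhere near $\xi$. We may translate $\xi$ to $0$. Near $0$ we have $\Omega=\{G>0\}$, where $G$ is analytic and $\nabla G(0)\neq0$. The three partial derivatives of $\widetilde G$ sum to zero, so at most one of them vanishes at $0$.

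If none vanishes, extend $G$ from a small neighbourhood of $0$ to $\R^2$ in such a way that $\nabla G$ stays close to $\nabla G(0)$. Then Theorem \ref{Thm=Lipschitz} applies to $\widetilde G$ on $V=\R^3$.

If one vanishes, we may assume that it is $\partial_0\widetilde G$. Indeed, a cyclic relabelling of the variables in the trilinear form only permutes the exponents \eqref{Eqn=Range} and changes $\Omega$ by a linear map. Near $0$ the boundary is then a graph $\xi_2=\gamma_0(\xi_1)$ with $\gamma_0'(0)=0$. A compact analytic curve contains no line segment, so $|\gamma_0'(u)|\asymp|u|^k$ near $0$ for some $k\geq1$. For small $\epsilon$, extend $\gamma_0|_{[0,\epsilon]}$ linearly to $[0,\infty)$, and then to an odd function $\gamma_+$. Then $|\gamma_+'(u)|\asymp\min(|u|,\epsilon)^k$ is a doubling weight, and Proposition \ref{Prop=Doubling} applies to $\gamma_+$. Define $\gamma_-$ in the same way from $\gamma_0|_{[-\epsilon,0]}$. Near $0$, either $1_\Omega$ or $1-1_\Omega$ equals almost everywhere
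\[
1_{\{\xi_1>0\}}1_{\{\xi_2>\gamma_+(\xi_1)\}}+1_{\{\xi_1\leq0\}}1_{\{\xi_2>\gamma_-(\xi_1)\}} .
\]
The factors that depend only on $\xi_1$ act as triangular truncations of $A_1$, so this symbol has the required property.
\end{proof}

\begin{remark}
Theorem \ref{Thm=Tree} is false if some $p_j<2$. Take the tree from Theorem \ref{Thm=Lipschitz} for $F=x_0-x_1+x_2$. Let $X_0=X_1$ be diagonal with entries $i2^{N+1}$, and let $X_2$ be diagonal with entries $2^i$, where $1\leq i\leq N$. Let $A_1=1$, let $A_2$ be the unitary Fourier matrix, and let all entries of $A_0$ be $1/N$. The $N^2$ spectral points with $x_0=x_1$ lie in different leaves, and each contributes $N^{-3/2}$. So the theorem would give $N^{1/2}\lesssim N^{1-1/p_0}$, which forces $p_0\geq2$. Any extension of Theorems \ref{ThmA}(i) and \ref{ThmB}(i) to exponents below $2$ must therefore use cancellation between the leaves. We do not address this here.
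\end{remark}

\section{Lower bounds for three or more arguments}\label{Sect=Lower}

In this section the exponents $1\leq p_1,\ldots,p_n\leq\infty$ are arbitrary, and $p$ may be less than $1$.

\begin{theorem}\label{Thm=Lower}
Let $F$ be a real $C^1$ function near $y\in\R^{n+1}$. Assume that $F(y)=0$ and that at least four of the numbers $\nu_j=\partial_jF(y)$ are non-zero. Let $\phi$ be a bounded Borel function equal to $1_{\{F>0\}}$ near $y$. There is $c>0$, depending only on $p$, with the following property. For every $N\geq16$ there are self-adjoint $X_j\in M_N$ such that $\phi$ is constant near each point of $\prod_j\spec(X_j)$ and
\[
\Vert M_\phi^X\Vert\geq c\log\log N .
\]
In particular $M_\phi$ is not multiplicatively bounded.
\end{theorem}

\begin{proof}
By padding with zeros it suffices to treat $N=2^L$ with $L\geq4$ even. Identify $\C^N$ with the tensor product of copies of $\C^2$ indexed by $\Z/L\Z$. Let $a$ be the matrix $\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ acting on the factor $0$. Let $b$ act as $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ on each factor $t$ with $0<t<L/2$, and trivially on the others. Let $U$ be the cyclic shift of the factors, so that $U^taU^{-t}$ acts on the factor $t$. Then for $0\leq t<L$,
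\begin{equation}\label{Eqn=Spin}
U^taU^{-t}\,b\,U^taU^{-t}=\epsilon(t)\,b,
\end{equation}
where $\epsilon(t)=-1$ for $0<t<L/2$ and $\epsilon(t)=1$ otherwise.

Write $U=\sum_{d=0}^{L-1}\omega^dE_d$, with $\omega=e^{2\pi i/L}$ and spectral projections $E_d$. For $\psi:\Z\to\C$ put
\[
Z(\psi)=\sum_{d_1,\ldots,d_4}\psi(d_1-d_2+d_3-d_4)\,E_{d_1}aE_{d_2}bE_{d_3}aE_{d_4}.
\]
By \eqref{Eqn=Spin}, the function $d\mapsto\omega^{td}$ is sent to $\epsilon(t)b$. Let $\psi_0$ be the indicator function of $[0,L/2)+L\Z$, and expand $\psi_0(d)=\sum_{t=0}^{L-1}c_t\omega^{td}$. The imaginary part of $c_t$ is $-L^{-1}\cot(\pi t/L)$ for odd $t$, and it is $0$ for even $t$. Hence $Z(\psi_0)=\lambda b$, where
\[
|\lambda|=\Big|\sum_t\epsilon(t)c_t\Big|\geq\frac1L\sum_{t\text{ odd}}|\cot(\pi t/L)|\gtrsim\log L .
\]
Only the values of $\psi$ on $(-2L,2L)$ enter into $Z(\psi)$. There $\psi_0$ is a signed sum of eight functions $1_{(\theta,\infty)}$ with $\theta\in\Z+\frac12$. Since $b$ is unitary, the (quasi-)triangle inequality gives one such $\theta$ with
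\begin{equation}\label{Eqn=Theta}
\Vert Z(1_{(\theta,\infty)})\Vert_p\gtrsim N^{1/p}\log L .
\end{equation}

Choose $j_1<j_2<j_3<j_4$ with $\nu_{j_k}\neq0$, and put $H=\sum_ddE_d$. For small $\eta>0$ set
\[
X_{j_1}=y_{j_1}+\frac{\eta(H-\theta)}{\nu_{j_1}},\qquad X_{j_k}=y_{j_k}+(-1)^{k-1}\frac{\eta H}{\nu_{j_k}}\quad(k=2,3,4),
\]
and let $X_j=y_j$ for all other $j$. At the spectral point labelled by $(d_1,\ldots,d_4)$ we have
\[
F=\eta\,(d_1-d_2+d_3-d_4-\theta)+o(\eta).
\]
So for small $\eta$, the symbol $\phi$ equals $1_{(\theta,\infty)}(d_1-d_2+d_3-d_4)$ near this point. Take $A_{j_2}=A_{j_4}=a$ and $A_{j_3}=b$, and let all other $A_j$ be $1$. Then $M_\phi^X(A_1,\ldots,A_n)=Z(1_{(\theta,\infty)})$ and $\prod_j\Vert A_j\Vert_{p_j}=N^{1/p}$. The estimate follows from \eqref{Eqn=Theta}, and the last claim from Lemma \ref{Lem=Matrices}(iii).
\end{proof}

This proves Theorem \ref{ThmA}(ii).

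\begin{corollary}\label{Cor=Trilinear}
Let $\Omega\subseteq\R^n$ be a domain with $C^1$ boundary. Suppose that it has a normal vector $(v_1,\ldots,v_n)$ for which at least four of the numbers
\[
v_1,\quad v_2-v_1,\quad\ldots,\quad v_n-v_{n-1},\quad-v_n
\]
are non-zero. Then $\Vert T^{(N)}_{1_\Omega}\Vert\geq c\log\log N$ for $N\geq16$. For $n\geq3$ this applies to the half-space $\{\sum_jj\xi_j>0\}$ and to every bounded $C^1$ domain.
\end{corollary}

\begin{proof}
Write $\Omega=\{G>0\}$ near the boundary point in question, with $\nabla G$ a non-zero multiple of $v$ at that point. Up to this factor, the listed numbers are the partial derivatives of $\widetilde G$. Now combine Theorem \ref{Thm=Lower} with Lemma \ref{Lem=Matrices}(iii). For $v=(1,2,\ldots,n)$ all $n+1$ numbers are non-zero. A bounded domain has this normal at a point where $\sum_jj\xi_j$ attains its maximum on $\overline\Omega$.
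\end{proof}

The trilinear Hilbert transform
\[
\mathrm{p.v.}\int f_1(x+t)f_2(x+2t)f_3(x+3t)\,\frac{dt}t
\]
has as its symbol a non-zero multiple of $2\cdot1_\Omega-1$, where $\Omega$ is the half-space above. Since the constant symbol is bounded by H\"older's inequality, this transform is not multiplicatively bounded for any exponents.

\begin{remark}
The proof of Theorem \ref{Thm=Lower} also works when the variables range over manifolds, as one may restrict each of them to a curve. For $n=2$ and variables of higher dimension we have no classification. For instance, we do not know whether the sign of $\det(x_0,x_1,x_2)$, with $x_j\in\R^3$, is a bounded symbol near a generic point of its zero set.
\end{remark}

\section{Convergence of triple correlations}\label{Sect=Ergodic}

Theorem \ref{ThmC} is a special case of the next result. Indeed, let $U$ implement $\alpha$ in the crossed product $\cM\rtimes_\alpha\Z$. Then
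\[
\tau(a_0\alpha^n(a_1)\alpha^{2n}(a_2))=\tau(U^{-2n}a_0U^na_1U^na_2).
\]

\begin{theorem}\label{Thm=AET}
Let $\cN$ be a von Neumann algebra with a faithful normal tracial state $\tau$. Let $U_j\in\cN$ be unitaries and let $A_j\in\cN$. Then the Ces\`aro means of $c(n)=\tau(U_0^nA_1U_1^nA_2U_2^nA_0)$ converge.
\end{theorem}

\begin{proof}
We may assume that the $A_j$ are contractions. Write $U_j=e^{2\pi iX_j}$, where the spectral measure $P^j$ of $X_j$ is concentrated on $[0,1)$. We use the notation of Section \ref{Sect=Tree} with $q^j_I=P^j_I$. All cubes below are dyadic subcubes of $[0,1)^3$, and those of side $2^{-s}$ are said to have generation $s$. Put $\theta(x)=x_0+x_1+x_2$. Let $G_k(u)$ be the sum of $\Lambda_Q$ over the cubes of generation $k$ whose least corner satisfies $\theta>u$. Proposition \ref{Prop=Balanced}, applied to the tree from the proof of Theorem \ref{Thm=Lipschitz}, gives $\sup_{k,u}|G_k(u)|<\infty$. We claim that for each $l\in\Z$,
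\begin{equation}\label{Eqn=Regulated}
\limsup_{k\to\infty}|G_k(l+u)-G_k(l+u')|\longrightarrow0\qquad\text{as }u,u'\to0\text{ with }uu'>0 .
\end{equation}

For $0<t\leq1$ let $\delta^t(Q)$ be the sum $\sum_j\delta_j(Q)$ computed for the operators $A_j/t$. Let $\Delta^t_s$ be the sum of the corresponding $\Delta_j(R)$ over all $j$ and all dyadic squares $R$ of side $2^{-s}$. Then $\Delta_s^t$ decreases in $s$ to a limit $\Delta^t_\infty$, and $\Delta^t_0\leq3t^{-2}$. Let $\cC_s$ be the set of cubes of generation $s$ that contain a point with $|\theta-l|\leq2^{-s}$, and put $\Theta_s^t=\sum_{Q\in\cC_s}\delta^t(Q)$. The parent of a cube in $\cC_{s+1}$ belongs to $\cC_s$. At most $5$ cubes of $\cC_s$ lie over one square of a coordinate plane, and at most $3$ cubes of a given generation over one square meet a given level set of $\theta$.

Start from the cubes of $\cC_s$, and repeatedly divide some cubes into eight, going no further than generation $k$. Suppose that in each generation at most $11$ divided cubes lie over any one square. For a box $Q$ arising in the division of a cube over the square $R$, the number $\iota_j(Q)$ is at most $\Delta_j(R)$ minus the sum of $\Delta_j$ over the four quarters of $R$. So Lemma \ref{Lem=Step} gives, with an absolute constant $C_0$,
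\begin{equation}\label{Eqn=Tail}
\sum_{Q\text{ leaf}}\delta^t(Q)\leq\Theta^t_s+C_0(\Delta^t_s-\Delta^t_k).
\end{equation}
In particular $\Theta_s^t+C_0\Delta_s^t$ decreases in $s$. Hence $\Theta_s^t\lesssim t^{-2}$, the sequence $\Theta^t_s$ has a limit $\Theta^t_\infty$, and $\Theta_s^t\geq\Theta_\infty^t-C_0(\Delta_s^t-\Delta^t_\infty)$.

Now let $uu'>0$ and $|u|,|u'|\leq2^{-s}$. Choose $k>s'>s$ with $4\cdot2^{-s'}<\min(|u|,|u'|)$. The slab between the planes $\theta=l+u$ and $\theta=l+u'$ is covered, within $[0,1)^3$, by the cubes of $\cC_s$. It meets no cube of $\cC_{s'}$. Starting from $\cC_s$, divide a cube of generation $i<k$ if it meets one of the two planes, or if $i<s'$ and it belongs to $\cC_i$. All cubes of $\cC_{s'}$ are then leaves. Up to sign, $G_k(l+u)-G_k(l+u')$ is a sum of terms $\Lambda_Q$ over some of the other leaves. By Lemma \ref{Lem=Trace} and \eqref{Eqn=Tail} its modulus is at most
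\[
13\int_0^1t^2\big(\Theta_s^t-\Theta_{s'}^t+C_0(\Delta_s^t-\Delta_k^t)\big)\,dt
\leq13\int_0^1t^2\big(\Theta_s^t-\Theta_\infty^t+2C_0(\Delta_s^t-\Delta_\infty^t)\big)\,dt .
\]
The last integrand is uniformly bounded, and it tends to $0$ pointwise as $s\to\infty$. This proves \eqref{Eqn=Regulated}.

Let $w\in C_c^\infty(\R)$ and $W(v)=\int w(t)e^{2\pi itv}\,dt$. By Poisson summation,
\[
\frac1N\sum_{n\in\Z}w(n/N)e^{2\pi in\theta}=\sum_{l\in\Z}W(N(\theta-l))=\sum_{l\in\Z}\int W'(v)\,1_{\{\theta>l+v/N\}}\,dv .
\]
The operators $2^{-k}\lfloor2^kX_j\rfloor$ converge in norm to $X_j$. Therefore
\[
S_N(w):=\frac1N\sum_{n\in\Z}w(n/N)c(n)=\lim_{k\to\infty}\sum_{l\in\Z}\int W'(v)\,G_k(l+v/N)\,dv .
\]
The function $G_k$ is constant on $(-\infty,0)$ and on $[3,\infty)$, and $W'$ is a Schwartz function with integral zero. So the terms with $l\notin\{0,1,2,3\}$ contribute $O(1/N)$ in total, uniformly in $k$. For the remaining four terms we use \eqref{Eqn=Regulated} with $u=v/N$ and $u'=v/N'$, together with Fatou's lemma and dominated convergence. It follows that $(S_N(w))_N$ is a Cauchy sequence. Finally $|c(n)|\leq1$, so
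\[
\limsup_{N\to\infty}\Big|S_N(w)-\frac1N\sum_{n=1}^Nc(n)\Big|\leq\Vert w-1_{[0,1]}\Vert_1 .
\]
The right side can be made arbitrarily small, and hence the Ces\`aro means are Cauchy as well.
\end{proof}

\end{document}
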